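\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Wcal}{\mathcal{W}}
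\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\e}{\epsilon}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\Step}[1]{\par\smallskip\noindent\textbf{Step #1}:\enspace\ignorespaces}

\begin{document}

\title[Periodic Subvarieties of General Endomorphisms]
{General Endomorphisms of $\mathbb{P}^n$ Have No Nontrivial Periodic Subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $n\ge2$ and $d\ge2$. We prove that outside of a proper Zariski
closed subset of the parameter space, a morphism $f:\PP^n\to\PP^n$ of
degree~$d$ has no preperiodic subvarieties other than points
and~$\PP^n$. No restriction is placed on the dimension, degree, period
or tail-length of the subvariety, or on the characteristic of the
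ground field. In particular, post-critically finite maps are not
Zariski dense in any characteristic. Together with a theorem of
Y.~Zhang, the result also proves a conjecture of DeMarco and Mavraki
on special subvarieties in all dimensions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{section:intro}

In dimension one, the maps whose critical points are all preperiodic
form a Zariski dense subset of the space of rational maps of any given
degree~$d\ge2$; see~\cite{DeMarco}. In higher dimension the critical
locus is a hypersurface, and Ingram, Ramadas and Silverman~\cite{IRS}
gave evidence that it is seldom preperiodic. We show here that this
has nothing to do with the hypersurface being critical: a general map
has no proper preperiodic subvariety of positive dimension at all.

Throughout, $n\ge2$ and $d\ge2$ are fixed, and
\[
  \FF := \text{an algebraically closed field of any characteristic.}
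\]
We write $\End_d^n$ for the scheme over~$\ZZ$ that parametrizes
morphisms $\PP^n\to\PP^n$ given by forms of degree~$d$. It is an open
subscheme of the projective space of coefficients.

\begin{definition}
A \emph{subvariety} of~$\PP^n$ is closed and irreducible. A
subvariety~$V$ is \emph{nontrivial} if $0<\dim V<n$. It is
\emph{preperiodic} for~$f$ if $f^{j+\ell}(V)=f^\ell(V)$ for some
$j\ge1$ and $\ell\ge0$, and \emph{periodic} if one can take $\ell=0$.
The map~$f$ is \emph{post-critically finite} (PCF) if its critical
locus satisfies $f^{j+\ell}(\Crit_f)\subseteq f^\ell(\Crit_f)$ for some
$j\ge1$ and $\ell\ge0$. The least such~$\ell$ is the \emph{tail-length}.
\end{definition}

The following is known in characteristic~$0$. By
\cite[Theorem~3]{IRS}, for $d\ge3$ the PCF maps of tail-length at
most~$2$ are not Zariski dense in~$\End_d^n$. Gauthier, Taflin and
Vigny~\cite{GTV} removed the restrictions on the degree and the
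tail-length, using arithmetic equidistribution and robust
bifurcations. DeMarco and Mavraki \cite[Conjecture~4.1]{DM} conjectured
a non-density statement in which the critical locus is replaced by an
arbitrary family of subvarieties. Gauthier and Taflin~\cite{GT} proved
it for $n=2$. Thus for each~$D$, the maps of~$\PP^2$ having a
preperiodic curve of degree at most~$D$ lie in a proper closed subset
that depends on~$D$. For $n\ge3$ they show that the nontrivial
preperiodic subvarieties of bounded degree of a general map lie in a
hypersurface. Without a bound on the degree, Fakhruddin~\cite{Fak}
proved that a \emph{very general} map has no nontrivial preperiodic
subvarieties. His theorem discards countably many hypersurfaces of
parameters, so it gives no information about maps defined
over~$\bar\QQ$.

Our main theorem says that a single hypersurface suffices, for all
subvarieties and all characteristics at once. It also says that
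degrees grow nearly as fast as the trivial bound
$\deg f^m(V)\le d^{m\dim V}\deg V$ allows.

\begin{theorem}
\label{theorem:main}
Let $n\ge2$, $d\ge2$ and $0<\e<1$. There is a homogeneous
polynomial~$\Delta$ in the coordinates of\/~$\End_d^n$, with integer
coefficients having no common factor, such that the following holds
for every~$\FF$. If $f\in\End_d^n(\FF)$ and $\Delta(f)\ne0$, then~$f$
is separable, and every nontrivial subvariety $V\subset\PP^n_\FF$
satisfies
\[
  \deg f^m(V)\ge d^{(\dim V-\e)m}
  \quad\text{for all sufficiently large $m$.}
\]
\end{theorem}

\begin{corollary}
\label{corollary:main}
For every~$\FF$, the set $\{\Delta\ne0\}$ is a non-empty Zariski open
subset of\/~$\End_d^n(\FF)$, and each~$f$ in this set has the following
properties\textup:
\begin{itemize}
\item[(a)] No nontrivial subvariety is preperiodic for~$f$.
\item[(b)] The map~$f$ is not PCF.
\item[(c)] The forward orbit of every point is finite or Zariski dense.
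\end{itemize}
\end{corollary}

The conjecture of DeMarco and Mavraki concerns a wider class of
subvarieties. One calls~$V$ \emph{$f$-special} if there are a
subvariety $Z\supseteq V$, an integer $j\ge1$ with $f^j(Z)=Z$, and a
polarized endomorphism~$\psi$ of~$Z$ commuting with~$f^j|_Z$, such
that~$V$ is preperiodic for~$\psi$. As formulated in~\cite{GT}, the
conjecture asserts that for each~$D$, the complex maps having a
nontrivial special subvariety of degree at most~$D$ are not Zariski
dense. We obtain it without the bound~$D$.

\begin{corollary}
\label{corollary:special}
Let $n\ge2$ and $d\ge2$. Then
\[
  \{f\in\End_d^n(\CC):\text{some nontrivial subvariety is $f$-special}\}
\]
is not Zariski dense in~$\End_d^n(\CC)$.
\end{corollary}

We do not compute~$\Delta$, and we do not determine which maps are
exceptional. One may ask the following.

\begin{question}
Is the set of $f\in\End_d^n(\CC)$ that have a nontrivial periodic
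subvariety itself Zariski closed?
\end{question}

\begin{remark}
Since~$\Delta$ is non-zero modulo every prime, the proportion of maps
in~$\End_d^n(\FF_q)$ having a nontrivial periodic subvariety
over~$\bar\FF_q$ is~$O(1/q)$, with a constant depending only on~$n$
and~$d$. By contrast, every \emph{point} of~$\PP^n(\bar\FF_q)$ is
preperiodic.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{theorem:main} is algebraic and does not use
\cite{GT} or~\cite{GTV}. If the degrees of the images of~$V$ grow too
slowly, then an iterate of~$f$ often identifies $n+1$ points of an
image of~$V$, along with the tangent planes at those points. On the
other hand, most images of~$V$ have Gauss maps of small degree. We show
that these two facts force many images of~$V$ to satisfy one
first-order differential equation, independent of~$V$, and that this is
impossible for general~$f$. The idea of getting such an equation from a
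big line bundle is due to Bogomolov~\cite{Bog}, who used it for curves
on surfaces of general type.
\end{remark}

The paper is arranged as follows. Section~\ref{section:examples}
describes the maps to which we later specialize.
Sections~\ref{section:generic} and~\ref{section:planes} show that the
generic map preserves no nontrivial subvariety and no proper family of
tangent planes, and Section~\ref{section:monodromy} computes the
monodromy of its iterates. The bigness theorem is proved in
Section~\ref{section:big} and is converted into a differential equation
in Section~\ref{section:canonical}. Section~\ref{section:proof}
contains the proofs of Theorem~\ref{theorem:main} and its corollaries.

\section{Notation and examples}
\label{section:examples}

We let~$\Ecal$ denote either the scheme~$\End_d^n$ over~$\ZZ$ or its
fiber over some~$\FF_p$, and we let~$K$ be the function field
of~$\Ecal$. \emph{The generic map} is the tautological element
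of~$\Ecal(K)$. A map over a larger field is \emph{generic} if it is
obtained from this one by an embedding of~$K$. All auxiliary fields in
Sections~\ref{section:examples}--\ref{section:big} have the same
characteristic as~$K$. We fix a standard chart $\AA^n\subset\PP^n$ and
write~$Df$ for the Jacobian matrix in this chart.

Every $f\in\End_d^n(\FF)$ is finite and flat of degree~$d^n$. We often
use the following consequence of finiteness.

\begin{remark}
\label{remark:component}
If~$Z\subseteq\PP^n$ is a non-empty closed set with $f^j(Z)\subseteq Z$
for some $j\ge1$, then~$f^j$ maps the finite set of components of~$Z$
of maximal dimension to itself. Hence one of them is periodic.
\end{remark}

\begin{example}[Invariant lines]
Preserving a given line imposes $(n-1)(d+1)$ linear conditions on~$f$,
and lines depend on $2(n-1)$ parameters. Over~$\CC$, the power map has
a finite non-zero number of invariant lines, since each is spanned by
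two fixed points. So the complex maps with an invariant line have
codimension $(n-1)(d-1)$. For $n=d=2$ they form a hypersurface, so
Corollary~\ref{corollary:main}(a) cannot always hold outside a set of
codimension~$2$.
\end{example}

\begin{example}[A symmetric power]
\label{example:sym}
Let~$s$ be transcendental over the prime field, and put
\[
  g(z)=\begin{cases}
    z^d+s&\text{if $d\ne0$ in $K$,}\\
    s\bigl(1+z^d/(z+1)\bigr)&\text{if $d=0$ in $K$.}
  \end{cases}
\]
In the second case $g'(z)=-sz^d/(z+1)^2$. In both cases~$g$ is
separable of degree~$d$, it fixes~$\infty$, and~$0$ is its only finite
critical point. The orbit of~$0$ is infinite, since the degree
of~$g^i(0)$ in~$s$ (its order of pole at $s=\infty$) increases with~$i$.

Let $\Phi=g\times\dots\times g$ act on~$(\PP^1)^n$, and let
$\pi:(\PP^1)^n\to\PP^n$ be the quotient by the symmetric group, given
on~$\AA^n$ by the elementary symmetric functions. As in
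\cite[Section~2]{IRS}, there is an $f_{\rm sym}\in\End_d^n$ with
$f_{\rm sym}\circ\pi=\pi\circ\Phi$. For general $y\in\AA^n$, the
map~$\pi$ is \'etale at the points of~$\Phi^{-i}(y)$ and sends them
bijectively onto $f_{\rm sym}^{-i}(\pi(y))$.
\end{example}

\begin{example}[A polynomial map with one double zero]
\label{example:gamma}
This is a variant of the hyperplane construction in
\cite[Section~6]{IRS}. Let~$k$ be an uncountable algebraically closed
field, and let $\alpha_1,\dots,\alpha_d\in k$ be distinct. Choose an
affine function~$\lambda$ of $z'=(z_1,\dots,z_{n-1})$ that
equals~$\alpha_1$ at one point of the grid
$\{\alpha_1,\dots,\alpha_d\}^{n-1}$ and avoids all of the~$\alpha_j$ at
the other points. Define $\gamma:\AA^n\to\AA^n$ by
\[
  \gamma_i=\prod_{j=1}^d(z_i-\alpha_j)\quad(i<n),\qquad
  \gamma_n=\bigl(z_n-\lambda(z')\bigr)\prod_{j=1}^{d-1}(z_n-\alpha_j).
\]
Then~$\gamma$ extends to an element of~$\End_d^n(k)$, and it has one
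double zero and $d^n-2$ simple zeros. In particular~$\gamma$, and hence
also the generic map, is separable.

If~$z'$ is a grid point with $\lambda(z')\ne\alpha_1$, then~$D\gamma$ is
diagonal at the simple zero $(z',\alpha_1)$ and is not diagonal at the
simple zero $(z',\lambda(z'))$. So after translating the source and
multiplying~$\gamma$ by a matrix, we may and do assume that
\[
  \gamma(0)=0,\qquad D\gamma(0)=I,
\]
and that there is a simple zero~$q_1$ such that $A:=D\gamma(q_1)$ is not
a scalar matrix.
\end{example}

\begin{example}[Non-archimedean horseshoes]
\label{example:horseshoe}
Let~$\Omega_k$ be the completed algebraic closure of~$k(\!(t)\!)$. Its
residue field is~$k$. Give~$\Omega_k^n$ the maximum norm, let~$\DD$ be
the closed unit ball, and for $q\in k^n$ let $B_q\subset\DD$ be the set
of points reducing to~$q$. Take $M\in\GL_n(k)$ and a map
$\phi\in\End_d^n(\Omega_k)$ with good reduction~$M\gamma$, and set
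\[
  f=t^{-1}\phi .
\]
If~$q$ is a simple zero of~$\gamma$, then by Hensel's lemma~$\phi$
maps~$B_q$ isometrically onto~$B_0$. So~$f$ has an inverse branch
$\sigma_q:\DD\to B_q$ that multiplies distances by~$|t|$. For
$x\in B_q$, the matrix $t\,Df(x)$ reduces to $M\,D\gamma(q)$.

We can arrange that~$f$ is generic, by adding to the coefficients of
the homogenization of~$M\gamma$ elements of~$t\,k[\![t]\!]$ that are
algebraically independent over~$k(t)$. In the same way, every element
of~$\End_d^n(k)$ is the reduction of a generic map over~$\Omega_k$.
\end{example}

\section{The generic map has no nontrivial periodic subvarieties}
\label{section:generic}

In characteristic~$0$ the next result is due to Fakhruddin~\cite{Fak}.
Like his proof, ours uses specialization and the Galois action on
periodic points. We need that action only on fixed points, which lets
the argument work in every characteristic.

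\begin{proposition}
\label{prop:generic}
A generic map over an algebraically closed field has no nontrivial
periodic subvarieties.
\end{proposition}

\begin{proof}
The $f^j$-invariant subschemes with a given Hilbert polynomial form a
scheme of finite type over~$K$. By Remark~\ref{remark:component}, it
therefore suffices to treat one generic map over one algebraically
closed field. We use induction on~$n$, the statement being empty for
$n=1$.

\Step1
\emph{There is a map whose nontrivial periodic subvarieties are all
lines through one fixed point.}

Let~$k$ be uncountable and algebraically closed, and let
$h\in\End_d^{n-1}(k)$ be generic. We regard~$h$ as a tuple of forms in
$z=(z_1,\dots,z_n)$. Choose a linear form~$\ell(z)$, not proportional
to~$z_1$, whose zero set is not contained in the branch locus of any
iterate of~$h$. Then for each~$i$, the form $\ell\circ h^i$ is
squarefree and coprime to $z_1\circ h^i$. Over $k_1=\overline{k(s)}$
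define
\[
  f_0[z:w]=\bigl[h(z):s^{-1}Q(z,w)\bigr],\qquad
  Q=w^d+\ell(z)w^{d-1}+\ell(z)z_1^{d-1}.
\]
The point $O=[0:\dots:0:1]$ is fixed by~$f_0$, and the derivative
of~$f_0$ at~$O$ is zero.

Let~$V$ be a nontrivial periodic subvariety for~$f_0$. The closure of
its projection from~$O$ is periodic for~$h$, so by induction it is a
point or~$\PP^{n-1}$. In the first case~$V$ is a line through~$O$.
Suppose that the second case occurs. Treating the~$z_i$ as independent
variables, we find a~$w_0$ algebraic over~$k(s,z)$ with $[z:w_0]\in V$.
Put
\[
  w_{i+1}=s^{-1}Q\bigl(h^i(z),w_i\bigr).
\]
Extend the $s$-adic absolute value of~$k(z)(s)$ to the finite extension
$k(s,z,w_0)$. The residue field~$E$ is a finite extension of~$k(z)$.

Some non-zero form $R\in k[s][z,w]$ vanishes on the finitely many
varieties~$f^i(V)$, so $R(h^i(z),w_i)=0$. The entries of~$h^i(z)$ are
algebraically independent over~$k$, so the Newton polygon of
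$R(h^i(z),w)$ does not depend on~$i$. Hence the~$|w_i|$ are bounded.
Since $|w_i|>1$ implies $|w_{i+1}|>|w_i|^d$, we have $|w_i|\le1$ for
all~$i$. It follows that each polynomial $Q(h^i(z),w)\in k(z)[w]$ has a
root in~$E$, namely the reduction of~$w_i$.

This polynomial is Eisenstein at every prime factor of $\ell\circ h^i$,
and it is separable because its derivative is non-zero. So the maximal
separable subextension of $E/k(z)$ is ramified at all of these primes.
There are infinitely many of them, because the squarefree forms
$\ell\circ h^i$ have unbounded degree. This is a contradiction.

\Step2
Let~$f$ be a generic map over~$\Omega_{k_1}$ with reduction~$f_0$. In
affine coordinates centered at~$O$, it is given by power series with
integral coefficients whose terms of degree at most~$1$ reduce to zero.
So~$f$ is a contraction of every closed ball about~$O$ whose radius is
less than~$1$ and close enough to~$1$. All orbits in the residue class
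of~$O$ therefore converge to a single fixed point~$o$.

Let~$V$ be a nontrivial periodic subvariety for~$f$. Its reduction is a
closed set of pure dimension $\dim V$ that is mapped into itself by an
iterate of~$f_0$. By Remark~\ref{remark:component} and Step~1, $V$ is a
curve and meets the residue class of~$O$. As~$V$ is closed and
periodic, it contains~$o$.

\Step3
The scheme $\{(f,x):f(x)=x\}$ is open in a projective bundle
over~$\PP^n$, so it is irreducible. The linear part of a map at a given
fixed point can be any general matrix. It follows that the fixed points
of our generic map~$f$ are conjugate over~$K$, and that the eigenvalues
at each one are algebraically independent over the prime field. In
particular the fixed points are simple, so there are $1+d+\dots+d^n$ of
them. Conjugates of periodic curves are periodic, so Step~2 implies
that~$V$ contains every fixed point.

At a fixed point there are no resonances among the eigenvalues, so~$f$
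is diagonal and linear in suitable formal coordinates. The ideal of~$V$
in the completed local ring is stable under an iterate of~$f$, which
acts on distinct monomials by distinct scalars. So this ideal is
generated by monomials, and the formal branches of~$V$ are coordinate
axes. Each axis is mapped isomorphically to itself by~$f$.

Hence $f(V)=V$, and~$f$ induces a separable self-map of degree~$d$ of
the normalization of~$V$ with at least $1+d+d^2$ fixed points. But a
smooth projective curve with such a self-map has genus at most~$1$, and
then the number of fixed points is at most $(1+\sqrt d)^2<1+d+d^2$.
\end{proof}

\section{The generic map preserves no family of tangent planes}
\label{section:planes}

From now on we fix an integer~$r$ with $1\le r\le n-1$. Let~$G$ be the
Grassmannian of $r$-dimensional subspaces of $n$-space, and put
\[
  X=\PP^n\times G,\qquad \rho=\dim G=r(n-r),\qquad N=\dim X=n+\rho .
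\]
A separable map~$f$ induces a rational self-map
\[
  F(x,\tau)=\bigl(f(x),Df(x)\tau\bigr)
\]
of~$X$. Its iterate~$F^j$ is regular on $D_j(f)\times G$, where~$D_j(f)$
is the open set of~$x$ such that $x,f(x),\dots,f^j(x)$ lie in~$\AA^n$
and~$f^j$ is \'etale at~$x$.

\begin{proposition}
\label{prop:planes}
Let~$f$ be the generic map, and let $Z\subseteq X_K$ be a closed set
that projects onto~$\PP^n$. Suppose that for some $j\ge1$, the
map~$F^j$ sends $Z\cap(D_j(f)\times G)$ into~$Z$. Then $Z=X_K$.
\end{proposition}

\begin{proof}
We use Examples~\ref{example:gamma} and~\ref{example:horseshoe}.
Since~$A$ is not scalar, in a general basis of~$k^n$ neither~$A$
nor~$A^{-1}$ has a zero entry. Let~$M$ be diagonal in such a basis, with
multiplicatively independent eigenvalues. After extending scalars
to~$\Omega_k$, we may assume that $f=t^{-1}\phi$, where~$\phi$ reduces
to~$M\gamma$.

Each sequence $u\in\{0,q_1\}^\NN$ determines a point
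$\lim_l\sigma_{u_1}\circ\dots\circ\sigma_{u_l}(0)$. These points are
distinct and form a set $\Lambda\subset D_j(f)$ on which~$f$ acts as the
shift. By Remark~\ref{remark:component} and
Proposition~\ref{prop:generic}, the set~$\Lambda$ is Zariski dense
in~$\PP^n$. For a finite word~$w$, let $\Lambda_w\subseteq\Lambda$
consist of the points whose sequence begins with~$w$. Let
$S_w\subseteq G(k)$ be the Zariski closure of the set of reductions of
all~$\tau$ such that $(x,\tau)\in Z$ for some $x\in\Lambda_w$. This set
is non-empty.

Suppose that $Z\ne X_K$. Then for some~$e$ there is a non-zero
polynomial map $x\mapsto\xi_x$ from~$\AA^n$ to $H^0(G,\Ocal(e))$ such
that~$\xi_x$ vanishes on the fiber~$Z_x$. Choose $x_0\in\Lambda$ with
$\xi_{x_0}\ne0$, and scale so that~$\xi_{x_0}$ has non-zero reduction.
For~$x$ near~$x_0$, the section~$\xi_x$ has the same reduction. Hence
$S_w\ne G(k)$ for some~$w$.

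Among such words, choose one for which $S:=S_w$ is minimal. Then
$S_{w'}=S$ for every word~$w'$ beginning with~$w$, so we may assume
that the length of~$w$ is divisible by~$j$. Put $A_0=M$ and
$A_{q_1}=MA$, and for a word $u=u_1\cdots u_l$ put
$A_u=A_{u_l}\cdots A_{u_1}$. If $j\mid l$, then an iterate of~$f^j$
maps~$\Lambda_{wuw}$ into~$\Lambda_w$, and after scaling its derivative
reduces to~$A_uA_w$. Thus $A_uA_wS\subseteq S$, and equality holds
because~$G$ is Noetherian.

Let $\Sigma\subseteq\GL_n(k)$ be the stabilizer of~$S$, with its reduced
structure. Taking~$u$ empty gives $A_w\in\Sigma$, so $A_u\in\Sigma$
whenever $j\mid l$. In particular~$\Sigma$ contains~$M^j$ and~$M^jA$, so
it contains the diagonal torus and~$A$. Its Lie algebra is stable under
the torus. It contains the diagonal matrices and also
$A\operatorname{diag}(1,0,\dots,0)A^{-1}$, which has no zero entry.
Decomposing into weight spaces, we see that it contains every matrix.
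So $\Sigma=\GL_n(k)$, which contradicts $\emptyset\ne S\ne G(k)$.
\end{proof}

\section{The monodromy of the preimage tree is maximal}
\label{section:monodromy}

The method of~\cite{IRS} rests on finding a fiber of~$f^m$ with just
one double point, and this is carried out there for $m\le2$. We first
do it for all~$m$.

\begin{lemma}
\label{lemma:transposition}
For every $m\ge1$ there are a map $f\in\End_d^n(\Omega_k)$ and a
point~$y$ such that $f^{-m}(y)$ has exactly $d^{nm}-1$ elements.
\end{lemma}

\begin{proof}
Let $\beta=0$ be an equation for the branch hypersurface of
$\gamma:\AA^n\to\AA^n$. Since~$\gamma$ has a double zero, the lowest
homogeneous part~$\beta_0$ of~$\beta$ has degree $\mu\ge1$. Since
$n\ge2$, the cone $\Ccal=\{\beta_0=0\}\subset k^n$ contains a
vector~$v\ne0$. The power maps of~$\GL_n$ are dominant, so we can choose
$M\in\GL_n(k)$ such that
\begin{equation}
\label{eqn:M}
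  M^iv\notin\Ccal\quad\text{and}\quad q\notin M^i\Ccal
\end{equation}
for all $1\le i\le m$ and all zeros $q\ne0$ of~$\gamma$. Let
$f=t^{-1}M\gamma$.

For $x\in\Omega_k^n\setminus\{0\}$, let $[x]\in\PP^{n-1}(k)$ be the
reduction of the line spanned by~$x$. We note three facts.
\begin{itemize}
\item Each point of~$f^{-1}(\DD)$ lies in~$\DD$ and reduces to a zero
  of~$\gamma$.
\item If $0<|x|<1$, then $|f(x)|=|x|/|t|$ and $[f(x)]=M[x]$.
\item A point $x\in\AA^n$ is a branch point of~$f$ exactly when
  $\beta(tM^{-1}x)=0$. If also $0<|x|\le1$, then~$[x]$ lies in~$M\Ccal$.
\end{itemize}
The polynomial $t^{-m\mu}\beta(t^mu)$ reduces to~$\beta_0(u)$, so it has
a zero~$u\in\DD$ reducing to~$v$. Then $x_0=t^{m-1}Mu$ is a branch point
of~$f$, and $y:=f^{m-1}(x_0)$ satisfies $|y|=1$ and $[y]=[M^mv]$.

Let~$x$ be any branch point with $f^i(x)=y$ for some $0\le i\le m-1$.
Let $l\le i$ be least with $|f^l(x)|=1$. Then $[f^l(x)]$ lies
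in~$M^{l+1}\Ccal$. If $l<i$, then~$f^l(x)$ reduces to a zero $q\ne0$
of~$\gamma$, contrary to~\eqref{eqn:M}. So $l=i$. This gives
$M^{m-1-i}v\in\Ccal$, so $i=m-1$ by~\eqref{eqn:M}. As~$f$ is injective
on~$B_0$, we conclude that $x=x_0$.

Thus $f^{-(m-1)}(y)$ has $d^{n(m-1)}$ points, and each of them
except~$x_0$ has~$d^n$ preimages. The branch point~$x_0$ has the $d^n-2$
simple preimages~$\sigma_q(x_0)$, and hence exactly one other.
\end{proof}

If~$f^m$ is \'etale over~$y$, then the disjoint union of the
sets~$f^{-i}(y)$ for $0\le i\le m$ is a rooted $d^n$-ary tree~$T_m$. We
pass from Lemma~\ref{lemma:transposition} to the Galois group in the
way that Odoni~\cite{Odoni} and Juul~\cite{Juul} do in dimension one.
Over~$\CC$, the orbits on pairs of leaves were determined by
Zhang~\cite{Zhang} using~\cite{GTV}.

\begin{proposition}
\label{prop:monodromy}
Let~$f$ be the generic map, and let~$y$ be the generic point
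of\/~$\PP^n_K$. Then the image~$\Gamma_m$ of the absolute Galois group
of~$K(y)$ in~$\Aut(T_m)$ is all of\/~$\Aut(T_m)$.
\end{proposition}

\begin{proof}
Over~$\Omega_k$, consider the finite flat self-map
$(f,x)\mapsto(f,f^m(x))$ of the smooth variety $\End_d^n\times\PP^n$.
Pull it back to the completed local ring at the point given by
Lemma~\ref{lemma:transposition}. The result is a product of regular
local rings, one of rank~$2$ and the others of rank~$1$.
Hence~$\Gamma_m$ contains an element acting on the leaves as a
transposition. The two transposed leaves necessarily have the same
parent.

The scheme $\{(f,x,x'):x\ne x',\ f(x)=f(x')\}$ is open in a projective
bundle over the space of triples $(x,x',f(x))$, so it is irreducible.
Thus~$\Gamma_1$ is doubly transitive. It contains a transposition, so it
is the symmetric group.

By induction,~$\Gamma_m$ maps onto~$\Aut(T_{m-1})$. A vertex~$x$ of
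level $m-1$ is itself a generic point of~$\PP^n_K$, so its stabilizer
acts on its children as the full symmetric group. Conjugating our
transposition, we obtain every transposition of two leaves with a common
parent. These generate the kernel of $\Aut(T_m)\to\Aut(T_{m-1})$.
\end{proof}

\section{A big line bundle}
\label{section:big}

\begin{definition}
The \emph{shape} of a tuple $(x_0,\dots,x_n)$ of distinct leaves
of~$T_m$ is the array $\theta=(\theta_{aa'})_{a\ne a'}$,
where~$\theta_{aa'}$ is the largest~$i$ such that
$f^{m-i}(x_a)=f^{m-i}(x_{a'})$.
\end{definition}

The tuples of a given shape form one orbit under~$\Aut(T_m)$. A shape
that occurs for one~$m$ occurs for every~$m$ larger than its entries.

Let $\Ucal_m\subset\Ecal\times\AA^n$ be the open set of~$(f,y)$ such
that $f^{-m}(y)\subset D_m(f)$. Given a shape~$\theta$, let
\[
  \Wcal=\Wcal_{\theta,m}\subset\Ecal\times X^{n+1}
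\]
be the scheme of tuples $\bigl(f,(x_0,\tau_0),\dots,(x_n,\tau_n)\bigr)$
such that the $(x_a,\tau_a)$ have a common image $(y,\tau)$ under~$F^m$,
with $(f,y)\in\Ucal_m$, and such that $(x_0,\dots,x_n)$ has
shape~$\theta$. It is finite \'etale over $\Ucal_m\times G$, and it is
integral by Proposition~\ref{prop:monodromy}. Let~$W$ be the closure
in~$X_K^{n+1}$ of its generic fiber. This is an integral projective
$K$-scheme of dimension~$N$.

On~$X^{n+1}$, let~$H_a$ and~$P_a$ be the hyperplane class and the
Pl\"ucker class of the factor with index~$a$, and put
\[
  H=H_0,\qquad L=\sum_{a=0}^n(H_a+P_a).
\]
The class~$L$ is very ample, and degrees in~$X^{n+1}$ are taken with
respect to it. The degree of a locally closed set is the sum of the
degrees of the components of its closure.

\begin{theorem}
\label{theorem:big}
Fix a shape~$\theta$ and an integer $c\ge1$. If~$m$ is sufficiently
large, then some positive multiple of $L-cH$ has a non-zero section
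on~$W$.
\end{theorem}

The proof compares two intersection numbers on~$W$. Below,
$C_1,C_2,\dots$ are positive constants that do not depend on~$m$.

\begin{lemma}
\label{lemma:upper}
We have $L^{N-1}\cdot H\le C_1d^{(n^2+n-1)m}$.
\end{lemma}

\begin{proof}
The maps $f^m\circ x_a$ agree on~$W$, so each~$H_a$ is numerically
equivalent to~$H$. On a dense open subset of~$W$ we have
\[
  \tau_a=Df^m(x_a)^{-1}Df^m(x_0)\,\tau_0 .
\]
Up to a scalar factor,~$Df^m$ is a matrix of polynomials of degree at
most~$2d^m$. Taking adjugates and exterior powers, we find that the
Pl\"ucker coordinates of~$\tau_a$ are proportional to sections of
$P_0+C_2d^m(H_0+H_a)$ that are not all zero. As these coordinates
generate~$P_a$, the class $P_0+C_2d^m(H_0+H_a)-P_a$ is effective.

Hence for $B=(n+1)P_0+C_3d^mH$, the class $B-L$ is numerically
equivalent to an effective one. The classes $B$, $L$ and~$H$ are nef, so
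\[
  L^{N-1}\cdot H\le B^{N-1}\cdot H=C_4d^{(n-1)m}\,P_0^\rho\cdot H^n,
\]
where we used $P_0^{\rho+1}=0$ and $H^{n+1}=0$. Finally, the projection
$(x_0,\tau_0):W\to X$ has degree at most $(d^{nm})^n$, so
$P_0^\rho\cdot H^n\le d^{n^2m}\deg G$.
\end{proof}

\begin{lemma}
\label{lemma:lower}
For large~$m$ we have $L^N\ge C_5d^{(n^2+n)m}$.
\end{lemma}

\begin{proof}
We specialize to Example~\ref{example:sym}. Throughout, $a$ runs over
$0,\dots,n$ and~$l$ runs over $1,\dots,n$.

\Step1
\emph{A large finite set.}
The product of~$n$ rooted $d$-ary trees, taken level by level, is a
$d^n$-ary tree. Choose in it $n+1$ vertices of shape~$\theta$, all at
one level. Going down~$n$ more levels, to a level that we call~$b$,
choose descendants $y_0,\dots,y_n$ of these vertices such that for
each~$l$, the components $y_{0,l},\dots,y_{n,l}$ are distinct. This is
possible because $d^n\ge n+1$.

Let $\eta=g^{b+1}(0)$. The backward orbit of~$\eta$ under~$g$
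avoids~$\infty$, and it meets the critical point~$0$ only at level
$b+1$. So through level~$b$ it is a full $d$-ary tree. We identify the
$l$th factor of our product with this tree in such a way that
$y_{l,l}=g(0)$. The~$y_a$ thereby become points of
$\Phi^{-b}(\eta,\dots,\eta)$.

For $m>b$, let~$S$ be the set of $z=(z_{a,l})\in(\AA^n)^{n+1}$ satisfying
\[
  g^{m-b}(z_{a,l})=y_{a,l}\quad(a\ne l),\qquad g^{m-b-1}(z_{l,l})=0 .
\]
All of these equations have simple roots, so
\begin{equation}
\label{eqn:S}
  \#S=d^{(n^2+n)(m-b)-n}.
\end{equation}
At a point of~$S$, the function $u_{a,l}:=(g^m)'(z_{a,l})$ vanishes if
and only if $a=l$.

\Step2
\emph{A variety of large degree for~$\Phi$.}
By the last observation, the scheme $\Phi^m(z_0)=\dots=\Phi^m(z_n)$ is
smooth of dimension~$n$ at the points of~$S$, with \'etale coordinates
$z_{1,1},\dots,z_{n,n}$. Let~$Y$ be the union of its components that
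meet~$S$. Each of them dominates~$\AA^n$ via~$\Phi^m(z_0)$. The general
point of each has shape~$\theta$, because~$\Phi^b$ is \'etale over
$(\eta,\dots,\eta)$, so that coincidences among vertices of level at
most~$b$ are locally constant.

Let $W'\subset X^{n+1}$ be the closure of the set of tuples
$(z_a,\tau_a)_a$ such that~$z$ is a general point of~$Y$ and
$D\Phi^m(z_a)\tau_a$ is independent of~$a$. It has pure dimension~$N$.
The matrices~$D\Phi^m(z_a)$ are diagonal, so up to a common factor the
Pl\"ucker coordinates of~$\tau_a$ are
\begin{equation}
\label{eqn:plucker}
  p_I(\tau_a)=p_I(\tau_0)\prod_{l\in I}u_{0,l}\prod_{l\notin I}u_{a,l},
  \qquad I\subset\{1,\dots,n\},\ \#I=r.
\end{equation}
Fix $\tau^*\in G$ with no Pl\"ucker coordinate equal to zero, and let
$z\in S$ and $a\ge1$. Near $(z,\tau^*)\in Y\times G$, the right-hand
side of~\eqref{eqn:plucker} is a unit if $a\in I$, and it is a unit
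times~$u_{a,a}$ if $a\notin I$. Both kinds of~$I$ exist because $0<r<n$.
In particular $W'\to Y\times G$ is an isomorphism over a neighborhood
of~$(z,\tau^*)$.

For each $a\ge1$ choose a set~$I_a$ not containing~$a$, and impose the
equation $p_{I_a}(\tau_a)=0$. Also impose on~$\tau_0$ a system of~$\rho$
linear equations having~$\tau^*$ as an isolated solution in~$G$.
As~$u_{a,a}$ is a non-zero function of~$z_{a,a}$ alone, each $z\in S$
gives an isolated solution on~$W'$ of these~$N$ equations. Multiplying
each equation by a section of the appropriate $L-P_a$ that does not
vanish at these solutions, we obtain~$N$ hyperplane sections.
B\'ezout's inequality now gives
\begin{equation}
\label{eqn:Wprime}
  \deg W'\ge\#S .
\end{equation}

\Step3
\emph{Passage to~$\PP^n$.}
Let~$\Pi$ be the rational self-map of~$X^{n+1}$ that acts on each factor
by $(z,\tau)\mapsto(\pi(z),D\pi(z)\tau)$. We restrict it to the open set
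where each~$z_a$ lies in~$\AA^n$ and has distinct coordinates, on which
it is \'etale. By Example~\ref{example:sym}, it maps a dense open subset
of~$W'$ into the fiber~$\Wcal_{f_{\rm sym}}$. For dimension
reasons,~$W'$ is a union of components of the closure of
$\Pi^{-1}(\Wcal_{f_{\rm sym}})$. Apply B\'ezout's inequality to the
intersection of $X^{n+1}\times\Wcal_{f_{\rm sym}}$ with the graph
of~$\Pi$. Since~$\Pi$ does not depend on~$m$, we get
\begin{equation}
\label{eqn:Wsym}
  \deg W'\le C_6\deg\Wcal_{f_{\rm sym}} .
\end{equation}

A general linear space of codimension~$N$ meets~$\Wcal_{f_{\rm sym}}$
transversally in $\deg\Wcal_{f_{\rm sym}}$ points. Extend scalars to an
algebraically closed field over which this space and~$f_{\rm sym}$ are
defined. Since~$\Wcal$ is smooth over~$\Ecal$, its intersection with the
linear space is \'etale over~$\Ecal$ at these points. So the geometric
generic fiber of the intersection has at least as many isolated points,
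and hence $L^N=\deg W\ge\deg\Wcal_{f_{\rm sym}}$. The lemma follows from
this inequality together with \eqref{eqn:S}, \eqref{eqn:Wprime}
and~\eqref{eqn:Wsym}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theorem:big}$]
This is an application of Siu's inequality
\cite[Theorem~2.2.15]{Laz}, whose proof we recall since~$K$ is
arbitrary. Choose a divisor $D\in|H|$ on~$W$. Some section of~$H$ does
not vanish at any associated point of~$D$, so
$h^0(D,eL-iH)\le h^0(D,eL)$ for $i\ge0$. Therefore
\begin{align*}
  h^0(W,eL-ecH)&\ge h^0(W,eL)-ec\,h^0(D,eL)\\
  &=\bigl(L^N-Nc\,L^{N-1}\cdot H\bigr)\frac{e^N}{N!}+O(e^{N-1}).
\end{align*}
By Lemmas~\ref{lemma:upper} and~\ref{lemma:lower}, the leading
coefficient is positive for large~$m$.
\end{proof}

\section{Subvarieties of small canonical degree}
\label{section:canonical}

In this section~$f$ is any geometric point of~$\Ecal$, with values in a
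field~$\FF$, and $V\subset\PP^n_\FF$ is a subvariety of dimension~$r$.
Let~$\bar V$ be its normalization, and write~$H$ also for the pullback
of the hyperplane class to~$\bar V$. We set
\[
  \kappa(V)=\frac{K_{\bar V}\cdot H^{r-1}}{\deg V},\qquad
  \delta_m(V)=\bigl[\FF(V):\FF(f^m(V))\bigr].
\]
We have $\delta_m(V)\le d^{nm}$, and the projection formula gives
\begin{equation}
\label{eqn:projection}
  \delta_m(V)\deg f^m(V)=d^{rm}\deg V .
\end{equation}
If~$V$ meets~$\AA^n$, then it has a Gauss map $x\mapsto T_xV\in G$, and
we let $\hat V\subset X$ be the closure of its graph. Otherwise we put
$\hat V=V\times G$. In both cases~$\hat V$ is irreducible.

\begin{lemma}
\label{lemma:kappa}
\leavevmode
\begin{itemize}
\item[(a)] If~$V$ meets~$\AA^n$, then the pullback~$P$ of the Pl\"ucker
  class to~$\bar V$ by the Gauss map satisfies
  $P\cdot H^{r-1}\le(\kappa(V)+r+1)\deg V$.
\item[(b)] If $V\not\subseteq\Crit_f$, then $\kappa(f(V))\le\kappa(V)/d$.
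\item[(c)] In all cases, $\kappa(f(V))\le C\max\{\kappa(V),1\}$,
  where~$C$ depends only on~$n$ and~$d$.
\end{itemize}
\end{lemma}

\begin{proof}
We work on smooth loci, discarding closed sets of codimension~$2$.

\noindent(a)\enspace
The Pl\"ucker coordinates of the Gauss map are the forms
$dz_{i_1}\wedge\dots\wedge dz_{i_r}$. They are sections of
$\Omega^r_{\PP^n}(r+1)$, so they pull back to sections of
$K_{\bar V}+(r+1)H$. Hence $K_{\bar V}+(r+1)H-P$ is effective.

\noindent(b)\enspace
The finite map from~$\bar V$ to the normalization of~$f(V)$ is
separable, so its ramification divisor is effective. It pulls back~$H$
to~$dH$, and the inequality follows.

\noindent(c)\enspace
In characteristic~$0$ the proof of~(b) always applies, so let the
characteristic be $p>0$. Put $E=\FF(V)$, $E'=\FF(f(V))$ and
$E_i=E'E^{p^i}$. There is an~$e$ with $p^e\le d^n$ such that $E_e/E'$ is
separable. Let~$Y_i$ be the normalization of~$f(V)$ in~$E_i$. Define the
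degree of a divisor on~$Y_i$ by pulling it back to $Y_0=\bar V$ and
intersecting with $H^{r-1}/\deg V$. Let~$\kappa_i$ be the degree
of~$K_{Y_i}$. Then $\kappa_0=\kappa(V)$, and
$d\,\kappa(f(V))\le\kappa_e$ as in~(b).

Since $E_{i+1}=E'E_i^p$, the map $\psi:Y_i\to Y_{i+1}$ is the quotient by
the foliation $\Fcal\subseteq T_{Y_i}$ of derivations that kill~$E'$.
The canonical bundle formula for such a quotient
\cite[Corollary~3.4]{Ekedahl} is
\[
  \psi^*K_{Y_{i+1}}=K_{Y_i}-(p-1)c_1(\Fcal)=pK_{Y_i}-(p-1)c_1(\Ncal),
\]
where $\Ncal\subseteq\Omega^1_{Y_i}$ is the annihilator of~$\Fcal$. The
saturated subsheaf~$\Ncal$ is generically spanned by the differentials
of affine coordinates on~$f(V)$. These become regular after twisting by
twice the hyperplane class of~$f(V)$, and that class has degree~$d$.
So~$c_1(\Ncal)$ has degree at least~$-2dr$, and
\[
  \kappa_{i+1}+2dr\le p(\kappa_i+2dr).
\]
Hence $\kappa_e\le d^n(\max\{\kappa_0,0\}+2dr)$, which proves~(c).
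\end{proof}

The closed set in the next proposition is the differential equation
mentioned in the introduction.

\begin{proposition}
\label{prop:equation}
For each $b\ge1$ there are an integer $m>b$ and a closed set
$\Zcal\subsetneq\Ecal\times X$ with the following property. Let~$f$ be a
geometric point of~$\Ecal$, and let~$V$ be a subvariety of dimension~$r$
such that
\[
  \kappa(V)\le1\quad\text{and}\quad\delta_b\bigl(f^{m-b}(V)\bigr)\ge n+1 .
\]
Then $V'=f^m(V)$ satisfies $\hat V'\subseteq\Zcal_f$.
\end{proposition}

\begin{proof}
Let $c=(n+1)(r+3)+1$. There are finitely many shapes~$\theta$ whose
entries are less than~$b$. Choose $m>b$ so that
Theorem~\ref{theorem:big} applies to all of them, and let~$\xi_\theta$
be the resulting sections. Over some non-empty open set
$U\subseteq\Ecal$, each~$\xi_\theta$ extends to the closure
of~$\Wcal_{\theta,m}$ in $\Ecal\times X^{n+1}$. Let~$\Zcal$ be the union
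of:
\begin{itemize}
\item the set $(\Ecal\setminus U)\times X$;
\item the complement of $\Ucal_m\times G$;
\item the images in $\Ucal_m\times G$ of the zero sets of
  the~$\xi_\theta$ on $\Wcal_{\theta,m}|_U$.
\end{itemize}
Each~$\Wcal_{\theta,m}$ is integral and finite over $\Ucal_m\times G$,
so~$\Zcal$ is a proper closed subset.

Suppose that~$V$ satisfies the hypotheses and that
$\hat V'\not\subseteq\Zcal_f$. Let~$y$ be the generic point of~$V'$. Then
$(f,y)\in\Ucal_m$, so~$V$ meets~$D_m(f)$ and $\FF(V)/\FF(V')$ is
separable. By the assumption on~$\delta_b$, there are $n+1$ embeddings
of~$\FF(V)$ over~$\FF(V')$ into a finite extension of~$\FF(V')$ that have
distinct restrictions to $\FF(f^{m-b}(V))$. Let~$\tilde V$ be the
normalization of~$V'$ in this extension. The embeddings give finite
surjective maps
\[
  x_0,\dots,x_n:\tilde V\longrightarrow\bar V .
\]
At the generic point of~$\tilde V$, they are leaves of the preimage tree
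of~$y$ with distinct ancestors at level~$b$. So their shape~$\theta$ has
entries less than~$b$.

Let~$\tau_a$ be the composition of~$x_a$ with the Gauss map of~$V$. Then
$Df^m(x_a)\tau_a=T_yV'$ for every~$a$. So $w=(x_a,\tau_a)_a$ is a
rational map from~$\tilde V$ to the fiber of~$\Wcal_{\theta,m}$ over~$f$,
and $w^*\xi_\theta\ne0$ by the definition of~$\Zcal$. As a map to the
closure of this fiber,~$w$ is regular in codimension~$1$. Hence a
positive multiple of $w^*(L-cH)$ is effective.

The ample classes~$x_a^*H$ are all numerically equivalent to one
class~$\tilde H$, since the maps $f^m\circ x_a$ agree.
Lemma~\ref{lemma:kappa}(a) gives
$w^*P_a\cdot\tilde H^{r-1}\le(r+2)\tilde H^r$. Therefore
\[
  0\le w^*(L-cH)\cdot\tilde H^{r-1}
  \le\bigl((n+1)(r+3)-c\bigr)\tilde H^r<0,
\]
which is absurd.
\end{proof}

\section{Proof that maps with periodic subvarieties are sparse}
\label{section:proof}

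Given~$f$ and an $r$-dimensional subvariety~$V$, we write $V_i=f^i(V)$.
For a closed set $\Zcal\subseteq\Ecal\times X$ we put
\[
  I(\Zcal)=\{i\ge0:\hat V_i\subseteq\Zcal_f\}.
\]

\begin{definition}
The set~$\Zcal$ is \emph{negligible} if for every $\e'>0$ there is a
non-empty open set $U\subseteq\Ecal$ such that~$I(\Zcal)$ has upper
density at most~$\e'$, for every geometric point~$f$ of~$U$ and
every~$V$ of dimension~$r$.
\end{definition}

The proof of the next lemma adapts the Noetherian induction used for the
density-zero form of the dynamical Mordell--Lang conjecture;
see~\cite{BGT}.

\begin{lemma}
\label{lemma:negligible}
Every proper closed subset of $\Ecal\times X$ is negligible.
\end{lemma}

\begin{proof}
Finite unions of negligible sets are negligible, because the~$\hat V_i$
are irreducible. We also have the following criterion. Suppose that for
each $j\ge1$ there is a negligible set~$\Zcal_j$ such that, for all~$f$
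and~$V$,
\begin{equation}
\label{eqn:return}
  i\in I(\Zcal)\ \text{and}\ i+j\in I(\Zcal)
  \quad\Longrightarrow\quad i\in I(\Zcal_j).
\end{equation}
Then~$\Zcal$ is negligible. Indeed, for any~$J$, the elements
of~$I(\Zcal)$ outside $I(\Zcal_1\cup\dots\cup\Zcal_J)$ are more than~$J$
apart, so they have upper density at most~$1/J$.

We first treat sets of the form $\Ycal\times G$ with
$\Ycal\subsetneq\Ecal\times\PP^n$ closed. Suppose that~$\Ycal$ is a
minimal counterexample. Its generic fiber has positive dimension, since
otherwise $I(\Ycal\times G)$ would be empty for all~$f$ in a non-empty
open set. By Remark~\ref{remark:component} and
Proposition~\ref{prop:generic}, the closed set
\[
  \Ycal_j=\bigl\{(f,x)\in\Ycal:(f,f^j(x))\in\Ycal\bigr\}
\]
is strictly smaller than~$\Ycal$. So $\Ycal_j\times G$ is negligible. It
satisfies~\eqref{eqn:return}, and we have a contradiction.

Now let~$\Zcal$ be a minimal counterexample among all proper closed
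sets. By the first case, it projects onto $\Ecal\times\PP^n$.
Let~$\Zcal_j$ be the set of $(f,x,\tau)\in\Zcal$ such that either
$x\notin D_j(f)$ or $F^j(x,\tau)\in\Zcal_f$. This set is closed, and it
is strictly smaller than~$\Zcal$ by Proposition~\ref{prop:planes}. So it
is negligible. If~$V_i$ meets~$D_j(f)$, then~$F^j$ maps a dense open
subset of~$\hat V_i$ into~$\hat V_{i+j}$. Hence~\eqref{eqn:return}
holds, and we again have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theorem:main}$]
We first find a suitable non-empty open subset of~$\Ecal$. It is enough
to do so for one value of~$r$ at a time.

\Step1
Choose~$b$ with $(\log n)/b<(\e/2)\log d$, and let~$m$ and~$\Zcal$ be as
in Proposition~\ref{prop:equation}. Let $\e'>0$. We apply
Lemma~\ref{lemma:negligible} to~$\Zcal$ and to the product of~$G$ with
the universal critical locus. This gives a non-empty open set
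$U\subseteq\Ecal$, which we may take to consist of separable maps, such
that for all~$f$ in~$U$ and all~$V$ of dimension~$r$, both
\[
  I(\Zcal)\quad\text{and}\quad I_{\rm crit}=\{i:V_i\subseteq\Crit_f\}
\]
have upper density at most~$\e'$. Fix such an~$f$ and~$V$.

\Step2
Put $v_i=\log\max\{\kappa(V_i),1/d\}$. By Lemma~\ref{lemma:kappa},
\[
  v_{i+1}-v_i\le\begin{cases}
    -\log d&\text{if $i\notin I_{\rm crit}$ and $\kappa(V_i)>1$,}\\
    0&\text{if $i\notin I_{\rm crit}$,}\\
    C'&\text{for all $i$,}
  \end{cases}
\]
where $C'>0$ depends only on~$n$ and~$d$. The~$v_i$ are bounded below.
Summing over~$i$, we find that $\{i:\kappa(V_i)>1\}$ has upper density at
most $(1+C'/\log d)\e'$.

\Step3
Let $J=\{i:\delta_b(V_i)\ge n+1\}$. If $i+m-b\in J$, then
Proposition~\ref{prop:equation} shows that $\kappa(V_i)>1$ or
$i+m\in I(\Zcal)$. So~$J$ has upper density at most~$C''\e'$, where
$C''=2+C'/\log d$. Degrees of field extensions multiply, so as
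$l\to\infty$,
\[
  \sum_{i<l}\log\delta_b(V_i)=b\log\delta_l(V)+O(1).
\]
The terms with $i\notin J$ are at most~$\log n$, and the others are at
most $nb\log d$. Therefore
\[
  \limsup_{l\to\infty}\frac{\log\delta_l(V)}{l}
  \le\frac{\log n}{b}+C''\e'n\log d .
\]
For $\e'=\e/(2nC'')$ the right-hand side is less than $\e\log d$.
By~\eqref{eqn:projection} we then have $\deg V_l\ge d^{(r-\e)l}$ for all
large~$l$.

\Step4
Taking~$\Ecal$ to be the scheme over~$\ZZ$, we obtain a non-zero
form~$\Delta_0$ with integer coefficients such that the conclusion of
the theorem holds whenever $\Delta_0(f)\ne0$. Write
$\Delta_0=e\Delta_1$, with $e\in\ZZ$ and~$\Delta_1$ primitive. For each
prime $p\mid e$, take~$\Ecal$ to be the fiber over~$\FF_p$. This gives a
non-zero form over~$\FF_p$ that has the same property in
characteristic~$p$, and we lift it to a primitive integral
form~$\Delta_p$. By Gauss's lemma
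$\Delta=\Delta_1\prod_{p\mid e}\Delta_p$ is primitive, and it has the
required property.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{corollary:main}$]
The set $\{\Delta\ne0\}$ is non-empty because~$\Delta$ is primitive. The
images of a preperiodic subvariety have bounded degree, so
Theorem~\ref{theorem:main} gives~(a). Since~$f$ is separable,~$\Crit_f$
is the support of a divisor of degree $(n+1)(d-1)>0$. If~$f$ were PCF,
then by Remark~\ref{remark:component} some~$f^\ell(\Crit_f)$ would have a
periodic component of dimension $n-1$. This proves~(b). Finally, the
closure of an infinite orbit contains a periodic subvariety of positive
dimension, which must be~$\PP^n$. This proves~(c).
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{corollary:special}$]
Zhang \cite[Theorem~A]{Zhang} proves that for $n,d\ge2$ there is a dense
Zariski open subset of~$\End_d^n(\CC)$ on which every dominant rational
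self-map of~$\PP^n$ that commutes with an iterate of~$f$ is itself an
iterate of~$f$. Let~$f$ lie in this set and satisfy $\Delta(f)\ne0$.
Suppose that a nontrivial~$V$ is $f$-special, with~$Z$ and~$\psi$ as in
the definition. Then~$Z$ is periodic and has positive dimension, so
$Z=\PP^n$ by Corollary~\ref{corollary:main}(a). Hence $\psi=f^i$ for
some~$i$, and $i\ge1$ because a polarized endomorphism has degree greater
than~$1$. So~$V$ is preperiodic for~$f$, contrary to
Corollary~\ref{corollary:main}(a).
\end{proof}

\end{document}
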